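\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\calE{\mathcal E}
\newcommand\calC{\mathcal C}
\newcommand\les{\lesssim}
\newcommand\ges{\gtrsim}
\newtheorem{theo}{Theorem}
\numberwithin{theo}{section}
\newtheorem{lema}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{con}{Condition}
\newtheorem{cj}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Multilinear restriction: a counterexample]{The multilinear restriction estimate: a counterexample and the role of regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that transversality alone does not imply the multilinear restriction estimate of Bennett, Carbery and Tao. In every dimension $n+1\ge3$ there are uniformly transversal Lipschitz hypersurfaces for which it fails by a power of the radius. As a consequence, the constant for smooth hypersurfaces with transversality $\nu$ is not $O(\nu^{-1/2})$, however many derivatives are bounded. In the opposite direction we prove the estimate and its localized refinement for all $C^1$ hypersurfaces, with a uniformity in the curvatures conjectured by Bejenaru and Chan. Finally, we show that there is a critical Lipschitz constant below which there is no loss at all and above which there is a power loss.
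\end{abstract}

\maketitle

\section{Introduction}

For $i=1,\dots,n+1$ let $\Sigma_i:U_i\to\R^{n+1}$ parametrize a hypersurface over a bounded open set $U_i\subset\R^n$, and let
\[
\calE_i f(x)=\int_{U_i}e^{ix\cdot\Sigma_i(\xi)}f(\xi)\,d\xi .
\]
The hypersurfaces are transversal if their unit normals satisfy, at all points,
\begin{equation}\label{normal}
|\det(N_1(\zeta_1),\dots,N_{n+1}(\zeta_{n+1}))|\ge\nu>0 .
\end{equation}
Bennett, Carbery and Tao \cite{BCT} made the following conjecture and proved it up to an $R^\epsilon$ loss.

\begin{cj}\label{CJ}
For smooth transversal hypersurfaces,
\begin{equation}\label{MRE}
\Big\|\prod_{i=1}^{n+1}\calE_if_i\Big\|_{L^{2/n}(\R^{n+1})}\le C\prod_{i=1}^{n+1}\|f_i\|_{L^2}.
\end{equation}
\end{cj}

\begin{theo}[\cite{BCT}]\label{TBCT}
For transversal $C^2$ hypersurfaces, every $\epsilon>0$ and every $R\ge1$,
\begin{equation}\label{AMRE}
\Big\|\prod_{i=1}^{n+1}\calE_if_i\Big\|_{L^{2/n}(B(0,R))}\le C(\epsilon)R^\epsilon\prod_{i=1}^{n+1}\|f_i\|_{L^2}.
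\end{equation}
\end{theo}

Bejenaru \cite{Be1} gave a short direct proof for smooth hypersurfaces, together with a refinement for inputs of small support. Tao \cite{Ta} proved the global estimate in $L^p$ for all $p>2/n$.

These estimates assume no curvature, yet their proofs use upper bounds on second or higher derivatives. The neighbouring inequalities suggest that such bounds are a technical matter. For hyperplanes, \eqref{MRE} is the Loomis--Whitney inequality and $C\approx\nu^{-1/2}$. Guth's endpoint multilinear Kakeya theorem \cite{Gu1} holds with the corresponding power of $\nu$ and no other parameter; see \cite{CV}. In $\R^3$ the weaker convolution form of \eqref{MRE} holds for $C^{1,\beta}$ surfaces \cite{BHT}, with constant $O(\nu^{-1/2})$ independent of their regularity \cite{KS}. For the paraboloid in $\R^3$, Ramos \cite{Ra} proved \eqref{AMRE} with the sharp dependence on $\nu$. One would therefore expect transversality alone to control the multilinear restriction constant. Our main result is that it does not.

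When the index $i$ is understood, we write $\xi=(\xi_i,\xi')$, where $\xi'\in\R^n$ collects the other coordinates.

\begin{defin}
Let $0\le L<1$. An \emph{$L$-system} consists of $n+1$ graphs $\{\xi_i=\varphi_i(\xi')\}$, $i=1,\dots,n+1$, parametrized by $\xi'$, where $\varphi_i:\R^n\to\R$ and
\[
|\varphi_i(\xi')-\varphi_i(\eta')|\le L|\xi'-\eta'|_\infty .
\]
\end{defin}

Every $L$-system is transversal. Indeed, the normals $e_i-\nabla\varphi_i$ are the rows of a matrix $I-B$, where $B$ has absolute row sums at most $L$. All eigenvalues of $B$ then have modulus at most $L$, so \eqref{normal} holds with $\nu=((1-L)/\sqrt2)^{n+1}$. The same bound holds for convex combinations of normals, so it survives mollification.

\begin{theo}\label{MAIN}
Let $n\ge2$ and $\frac12<L<1$. There are an $L$-system, a bounded open set $U\subset\R^n$ and $c>0$ such that for every large $R$ there are nonzero $f_i\in L^2(U)$ with
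\[
\Big\|\prod_{i=1}^{n+1}\calE_if_i\Big\|_{L^{2/n}(B(0,R))}\ge R^{c}\prod_{i=1}^{n+1}\|f_i\|_{L^2}.
\]
\end{theo}

By H\"older's inequality, the global $L^p$ estimate then fails on an interval of exponents $p>2/n$. Taking cylinders over the example in $\R^k$, we see that the $k$-linear estimate in $L^{2/(k-1)}$ fails by a power whenever $3\le k\le n+1$. The $f_i$ in our example are supported on flat pieces whose normal is exactly $e_i$. Thus the failure cannot be seen from the directions of the waves.

Theorem \ref{MAIN} has a consequence for smooth hypersurfaces.

\begin{theo}\label{NU}
Let $n\ge2$ and $m\ge2$. There are $c>0$ and a bounded open set $U\subset\R^n$ with the following property. For a sequence of $\nu\to0$ there are smooth graphs $\Sigma_i(\eta)=(\eta,h_i(\eta))$ satisfying \eqref{normal}, with $|\partial^\beta h_i|\le1$ on $U$ for $|\beta|\le m$, and nonzero $f_i\in L^2(U)$, such that
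\[
\Big\|\prod_{i=1}^{n+1}\calE_if_i\Big\|_{L^{2/n}(B(0,1/\nu))}\ge \nu^{-\frac12-c}\prod_{i=1}^{n+1}\|f_i\|_{L^2}.
\]
One can instead have $|\partial^\beta h_i|\le C_\beta$ for all $\beta$, uniformly in $\nu$, with $\nu^{-c}$ replaced by $\exp(c\sqrt{\log(1/\nu)})$.
\end{theo}

So the affine invariant form of the multilinear Kakeya theorem has no counterpart in Conjecture \ref{CJ}, and Ramos's theorem does not extend to hypersurfaces with bounded $C^m$ norm.

We next show that Theorem \ref{MAIN} is borderline: continuity of the normals restores \eqref{AMRE}. We prove this for all levels of multilinearity $2\le k\le n+1$, and with localization. In this statement $\calE_if=\int_{S_i}e^{ix\cdot\zeta}f\,d\sigma$, where $d\sigma$ is surface measure.

\begin{con}\label{C}
The sets $S_1,\dots,S_k\subset B(0,1)$ are $C^1$ hypersurfaces with unit normals $N_i$. Each $S_i'\subset S_i$ is a $C^1$ submanifold of codimension $c_i\ge0$ in $S_i$, with $S_i'=S_i$ if $c_i=0$, and $\pi^i_\zeta$ is the orthogonal projection onto its normal space at $\zeta$. There are $0<\kappa_i\le1$, $\nu>0$ and a function $\omega$, with $\omega(t)\to0$ as $t\to0$, such that:
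\begin{enumerate}
\item[(a)] $N_i$ varies by at most $2\kappa_i$ on $S_i$, and $|N_i(\zeta)\cdot(\xi-\eta)|\le\kappa_i\omega(t)|\xi-\eta|$ for $\zeta\in S_i$ and $\xi,\eta\in S_i\cap B(\zeta,t)$;
\item[(b)] $|\pi^i_\zeta(\xi-\eta)|\le\omega(t)|\xi-\eta|$ for $\zeta\in S_i'$ and $\xi,\eta\in S_i'\cap B(\zeta,t)$;
\item[(c)] if each $V_i$ is a normal space to $S_i$ or to $S_i'$, then orthonormal bases of $V_1,\dots,V_k$ together span a parallelepiped of volume at least $\nu$.
\end{enumerate}
\end{con}

Compact $C^1$ manifolds always satisfy (a) and (b) with $\kappa_i=1$. Smaller values of $\kappa_i$ are available when $S_i$ has small curvature. Fix points $\zeta_i^0\in S_i$ and let
\[
P=\Big\{\sum_{i=1}^kt_i\kappa_i^{-1}N_i(\zeta_i^0)+y:\ |t_i|\le1,\ |y|\le1\Big\}\supset B(0,1).
\]

\begin{theo}\label{CONE}
Assume Condition \ref{C}, and let $f_i$ be supported within distance $\mu_i\le1$ of $S_i'$. Then for all $\epsilon>0$ and $R\ge1$,
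\[
\Big\|\prod_{i=1}^{k}\calE_if_i\Big\|_{L^{2/(k-1)}(RP)}\le C(\epsilon)R^\epsilon\prod_{i=1}^{k}\mu_i^{c_i/2}\|f_i\|_{L^2},
\]
where $C(\epsilon)$ depends only on $\epsilon,n,\nu$ and $\omega$.
\end{theo}

For smooth manifolds and $\kappa_i=1$, estimates of this kind are due to Bejenaru \cite{Be1,Be2}; see also Beltran, Duncan and Hickman \cite{BDH}. Bejenaru and Chan \cite[Section 1.1]{BC} use them on $RP$ with an extra factor $\max_i\kappa_i^{-\epsilon}$, and conjecture that this factor can be removed. Theorem \ref{CONE} removes it.

Our last result says that among Lipschitz hypersurfaces nothing lies between the endpoint estimate and a power loss.

\begin{theo}\label{DICH}
For each $n\ge2$ there is $L_n\in[0,\frac12]$ with the following properties.
\begin{enumerate}
\item If $L<L_n$, then every $L$-system satisfies \eqref{MRE}, with $C=C(n,L)$.
\item If $L_n<L<1$, then the conclusion of Theorem \ref{MAIN} holds.
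\item The estimate \eqref{MRE} holds for all compact transversal $C^1$ hypersurfaces if and only if $L_n>0$.
\end{enumerate}
\end{theo}

We do not know whether $L_n>0$, and we neither prove nor disprove Conjecture \ref{CJ}. Theorem \ref{DICH} shows that the conjecture would follow from the weaker estimate \eqref{AMRE} for all $L$-systems with one fixed $L>0$.

The counterexample has two ingredients. First, the periodic form of \eqref{MRE} fails with constant $1$ for three trinomials, because of a cubic resonance. Second, Lipschitz graphs can repeat this small gain at every scale. Amplifying a Taylor expansion by a Riesz product is the method used by Green and Ruzsa \cite{GR} and by Mockenhaupt and Schlag \cite{MS} for the Hardy--Littlewood majorant problem. For recent power-loss examples in the linear Mizohata--Takeuchi problem, see \cite{CK}. The proof of Theorem \ref{CONE} follows Guth \cite{Gu2} and Bejenaru \cite{Be1} in applying the Loomis--Whitney inequality once per scale. In place of wave packets or commutators, it uses only that $|\calE_if_i|^2$ has its spectrum in a cone. Lipschitz curves appear on the physical side in \cite{Gu2}; our Lipschitz objects are on the frequency side.

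\section{Notation and Loomis--Whitney inequalities}

\subsection{Notation}
We write $d=n+1$. The notation $A\les B$ means $A\le CB$, and $A\approx B$ means $A\les B\les A$. Integrals over $\T^d=(\R/2\pi\Z)^d$ are taken with respect to the probability measure.

A set $A\subset\R^d$ is \emph{$(L,i)$-flat} if
\[
|\xi_i-\eta_i|\le L|\xi'-\eta'|_\infty\qquad\text{for all }\xi,\eta\in A .
\]
Such a set lies on the graph of $\varphi(\xi')=\inf_{\eta\in A}(\eta_i+L|\xi'-\eta'|_\infty)$, which is $L$-Lipschitz for the norm $|\cdot|_\infty$.

\subsection{A periodic Loomis--Whitney inequality}
We say that $\mathbf P(L)$ holds if
\begin{equation}\label{PER}
\int_{\T^d}\prod_{i=1}^d|u_i|^{2/n}\le\prod_{i=1}^d\|u_i\|_{L^2(\T^d)}^{2/n}
\end{equation}
for all trigonometric polynomials $u_i$ with $(L,i)$-flat spectra. The statement $\mathbf P(0)$ is the Loomis--Whitney inequality, and $\mathbf P(L)$ becomes stronger as $L$ increases.

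\begin{lema}\label{EX}
If $n\ge2$, then $\mathbf P(\frac12)$ is false.
\end{lema}

\begin{proof}
First let $d=3$. Put
\[
a_1=(2,-1,-1),\qquad a_2=(-1,2,-1),\qquad a_3=(-1,-1,2),
\]
and $z_j=e^{ia_j\cdot x}$. The integer relations among the $a_j$ are the multiples of $a_1+a_2+a_3=0$. For small $t>0$ define
\[
u_1=1-t(z_2+z_3),\qquad u_2=1-t(z_1+z_3),\qquad u_3=1-t(z_1+z_2).
\]
The spectrum $\{0,a_2,a_3\}$ of $u_1$ is $(\frac12,1)$-flat, because its nonzero differences are $\pm a_2$, $\pm a_3$ and $\pm(0,3,-3)$. The other two spectra are flat by symmetry.

Define coefficients $c_\beta$ by
\[
(1+y_2+y_3)^{1/2}(1+y_1+y_3)^{1/2}(1+y_1+y_2)^{1/2}=\sum_\beta c_\beta y^\beta .
\]
Up to monomials divisible by a square,
\[
(1+y_j+y_l)^{1/2}=1+\tfrac12(y_j+y_l)-\tfrac14y_jy_l .
\]
Hence $c_0=1$, $c_{e_j}=1$ and
\[
c_{(1,1,1)}=2\cdot\tfrac18-3\cdot\tfrac14=-\tfrac12 .
\]
The series $v=\sum_\beta c_\beta(-t)^{|\beta|}z^\beta$ converges absolutely, and $v^2=u_1u_2u_3$. The integral of $z^\beta\bar z^{\beta'}$ is $1$ if $\beta-\beta'\in\Z(1,1,1)$, and $0$ otherwise. Therefore
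\[
X:=\int_{\T^3}|u_1u_2u_3|=\int_{\T^3}|v|^2=1+3t^2+2c_{(1,1,1)}(-t)^3+O(t^4)=1+3t^2+t^3+O(t^4).
\]
On the other hand,
\[
Y:=\prod_{i=1}^3\|u_i\|_{L^2}=(1+2t^2)^{3/2}=1+3t^2+O(t^4).
\]
Thus $X>Y$ for small $t$.

For $d>3$, keep $u_1,u_2,u_3$ and take $u_i=v(x_1,x_2,x_3)$ for $i\ge4$. The spectrum of $v$ is $(0,i)$-flat for these $i$. The left side of \eqref{PER} is $X$, and the right side is $Y^{2/n}X^{(n-2)/n}<X$. The strict inequality persists when $v$ is replaced by a long partial sum.
\end{proof}

\subsection{A discrete Loomis--Whitney inequality}
Let $J_1,\dots,J_k\subset\{1,\dots,d\}$ be disjoint, and let $g_i\ge0$ be functions on $\Z^{J_i^c}$. Then
\begin{equation}\label{LWd}
\sum_{z\in\Z^d}\prod_{i=1}^kg_i(z_{J_i^c})^{\frac1{k-1}}\le\prod_{i=1}^k\Big(\sum g_i\Big)^{\frac1{k-1}}.
\end{equation}
This is a variant of \cite[Lemma 2.1]{Be1}. To prove it, fix the coordinates outside $\bigcup J_i$ and apply the Loomis--Whitney inequality to the $k$ blocks $J_i$. Then sum over the fixed coordinates, using H\"older's inequality with $k$ equal exponents and the inclusion $\ell^1\subset\ell^{k/(k-1)}$.

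\section{The amplification argument for Theorem \ref{MAIN}}

Theorem \ref{MAIN} follows from Lemma \ref{EX} and the next proposition, applied with $L_0=\frac12$ and with $N$ chosen so that $\lambda^N\approx R$.

\begin{prop}\label{AMP}
Suppose that $\mathbf P(L_0)$ fails and $0<L_0<L<1$. Then there are an $L$-system with compactly supported $\varphi_i$, a bounded open set $U$, and numbers $\lambda\ge2$, $\gamma>1$, $c>0$ with the following property. For every $N\ge1$ there are nonzero $f_i\in C_c^\infty(U)$ such that
\begin{equation}\label{gain}
\int_{[0,2\pi\lambda^{N-1}]^d}\prod_{i=1}^d|\calE_if_i|^{2/n}\ge c\gamma^N\prod_{i=1}^d\|f_i\|_{L^2}^{2/n}.
\end{equation}
Moreover, $\varphi_i$ is constant on the ball of radius $c\lambda^{-N}$ about each point of the support of $f_i$.
\end{prop}

\begin{proof}
Let $u_i=\sum_{a\in A_i}c^i_ae^{ia\cdot x}$ violate \eqref{PER}, with $A_i\subset\Z^d$ finite and $(L_0,i)$-flat. Normalize so that $\|u_i\|_{L^2}=1$. Then $G=\prod_i|u_i|^{2/n}$ is continuous and has mean greater than $1$. Below, $\lambda$ is a large integer.

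\emph{The surfaces.} Choose $D\ge1$ with $A_i\subset[-D,D]^d$ for all $i$, and $b$ with $L_0(b-D)\ge D$. Let
\[
F_i=\{\xi:\ \xi_i=0,\ \xi'\in[b,b+1]^n\},
\]
and
\[
X_i=\bigcup_{N\ge1}\Big\{\sum_{j=0}^{N-1}\lambda^{-j}a^j+\lambda^{-N}\xi:\ a^j\in A_i,\ \xi\in F_i\Big\}.
\]
We regard $a^0,\dots,a^{N-1},\xi$ as the digits of a point of $X_i$, and we claim that $X_i$ is $(L,i)$-flat.

Consider two different digit strings. A digit in $F_i$ ends its string and $A_i\cap F_i=\emptyset$, so there is a first position $j$ at which the strings have different digits. Let $\zeta$ be the difference of those digits. If both digits lie in $F_i$, the two points differ by $\lambda^{-j}\zeta$ and $\zeta_i=0$.

Otherwise $|\zeta'|_\infty\ge1$ and $|\zeta_i|\le L_0|\zeta'|_\infty$. For two digits in $A_i$ this follows from flatness and integrality. For one digit in each set it follows from the choice of $b$. The later digits change each coordinate of the difference by at most $\lambda^{-j}\tau$, where $\tau=2(b+1)/(\lambda-1)$. For large $\lambda$, the two points therefore have different projections $\xi'$, and the slope between them is at most
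\[
\frac{L_0|\zeta'|_\infty+\tau}{|\zeta'|_\infty-\tau}\le\frac{L_0+\tau}{1-\tau}\le L .
\]
This proves the claim.

The set $X_i$ is bounded. Hence its union with $\{\xi_i=0,\ |\xi'|_\infty\ge C\}$ is still $(L,i)$-flat when $C$ is large. Let $\varphi_i$ be an $L$-Lipschitz function whose graph contains this union, and let $U=(-C,C)^n$.

\emph{The data.} Fix a nonzero $\psi\in C_c^\infty((b,b+1)^n)$ with $\psi\ge0$, and put $\Psi(y)=\int e^{iy\cdot\eta}\psi(\eta)\,d\eta$. Define
\[
f_i(\xi')=\sum_{a^0,\dots,a^{N-1}\in A_i}c^i_{a^0}\cdots c^i_{a^{N-1}}\;\psi\Big(\lambda^N\Big(\xi'-\sum_{j=0}^{N-1}\lambda^{-j}(a^j)'\Big)\Big).
\]
The summands are compactly supported in disjoint cubes of side $\lambda^{-N}$. On each such cube $\varphi_i$ equals the constant $\sum_j\lambda^{-j}a^j_i$. This gives the last assertion of the proposition, and also
\[
\|f_i\|_{L^2}^2=\lambda^{-nN}\|\psi\|_{L^2}^2,\qquad
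\calE_if_i(x)=\lambda^{-nN}\Psi(\lambda^{-N}x')\prod_{j=0}^{N-1}u_i(\lambda^{-j}x).
\]
On the cube in \eqref{gain} we have $|\lambda^{-N}x'|_\infty\le2\pi/\lambda$. Hence $|\Psi(\lambda^{-N}x')|\ge\frac12\int\psi$ there, if $\lambda$ is large. Substituting $x=\lambda^{N-1}y$, we see that the left side of \eqref{gain} is at least a constant independent of $N$ times
\[
\lambda^{-2dN}\lambda^{dN}\int_{\T^d}\prod_{j=0}^{N-1}G(\lambda^jy)\,dy .
\]
Also $\prod_i\|f_i\|_{L^2}^{2/n}\approx\lambda^{-dN}$. It remains to bound the last integral from below by $\gamma^N$.

Partition $\T^d$ into cubes of side $2\pi/\lambda$, and let $G_\lambda$ be equal on each cube to the infimum of $G$ over it. For large $\lambda$, the mean $\gamma$ of $G_\lambda$ exceeds $1$. The function $G_\lambda(\lambda^jy)$ depends only on the $(j+1)$-st base $\lambda$ digits of the coordinates of $y/2\pi$. These functions are therefore independent, and their product has mean $\gamma^N$. Since $G\ge G_\lambda\ge0$, the proof is complete.
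\end{proof}

\section{The rescaling argument for Theorem \ref{NU}}\label{SNU}

Apply Proposition \ref{AMP} with $L_0=\frac12$ and $L=\frac34$. Convolve $\varphi_i$ with a smooth probability density at a scale slightly smaller than $c\lambda^{-N}$. The resulting functions $\varphi_i^N$ still form an $L$-system, and they agree with $\varphi_i$ on the support of $f_i$. Hence \eqref{gain} is unchanged. Furthermore,
\begin{equation}\label{der}
|\partial^\beta\varphi_i^N|\les_\beta\lambda^{(|\beta|-1)N},\qquad|\beta|\ge1 .
\end{equation}

Let $e=d^{-1/2}(1,\dots,1)$. The derivative of $\xi_i-\varphi_i^N(\xi')$ in the direction $e$ is at least $(1-L)d^{-1/2}$. So each of the $d$ surfaces is also a graph
\[
\{\eta+H_i(\eta)e:\ \eta\in e^\perp\}
\]
over the same hyperplane $e^\perp\simeq\R^n$. The implicit function theorem, applied after a dilation by $\lambda^N$, shows that $H_i$ also satisfies \eqref{der}. The change of parameter $\xi'\mapsto\eta$ is bi-Lipschitz, uniformly in $N$. Writing $x=y+se$ with $y\in e^\perp$, we thus have
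\[
\calE_if_i(x)=\int e^{i(y\cdot\eta+sH_i(\eta))}g_i(\eta)\,d\eta,\qquad\|g_i\|_{L^2}\approx\|f_i\|_{L^2}.
\]
The $g_i$ are supported in a fixed bounded open set, on which $|H_i|\les1$.

For $0<\theta<1$ let $h_i=\theta H_i$, and let $\calE_i^\theta$ be the extension operator of the graph of $h_i$. The determinant of the normals $(-\theta\nabla H_i,1)$ is $\theta^n$ times its value for $\theta=1$. Hence \eqref{normal} holds with $\nu\approx\theta^n$. Since $\calE_i^\theta g_i(y,s)=\calE_if_i(y+\theta se)$, the bound \eqref{gain} gives
\[
\Big\|\prod_i\calE_i^\theta g_i\Big\|_{L^{2/n}(B(0,C\lambda^N/\theta))}\ges\theta^{-n/2}\gamma^{nN/2}\prod_i\|g_i\|_{L^2}\approx\nu^{-1/2}\gamma^{nN/2}\prod_i\|g_i\|_{L^2}.
\]

Take $\theta=\lambda^{-mN}$. For large $N$, \eqref{der} gives $|\partial^\beta h_i|\le1$ for $|\beta|\le m$. We also have $C\lambda^N/\theta\le1/\nu$, since $n,m\ge2$, and $\gamma^{nN/2}$ is comparable to a fixed positive power of $1/\nu$. This proves the first assertion.

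For the second, take $\theta=\lambda^{-N^2}$. Then every derivative of $h_i$ is bounded uniformly in $N$, the radius is again at most $1/\nu$ for large $N$, and $N\approx\sqrt{\log(1/\nu)}$. \qed

\section{The induction argument for Theorem \ref{CONE}}

We first prove an estimate in coordinates, which involves no derivatives. Let $K\ge2$ be an integer. Let $I_1,\dots,I_k\subset\{k+1,\dots,d\}$ be disjoint, with $|I_i|=c_i$. For $i\le k$ let $A_i\subset\R^d$ be a bounded Borel set such that every $\zeta\in A_i-A_i$ satisfies
\begin{equation}\label{chords}
\begin{aligned}
|\zeta_i|&\le K^{-1}|\zeta|_\infty,\\
|\zeta_l|&\le K^{-1}|\zeta|_\infty+\mu_i&&\text{for }l\in I_i,\\
|\zeta_l|&\le1&&\text{for }l=i\text{ and for }l>k .
\end{aligned}
\end{equation}
By the first line, $A_i$ is $(K^{-1},i)$-flat. We parametrize it by $\xi'$ and let $\calE_i$ be its extension operator.

\begin{prop}\label{IND}
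There is $C=C(n)$ such that, for every cube $Q_0$ of side $R\ge1$,
\[
\int_{Q_0}\prod_{i=1}^k|\calE_if_i|^{\frac2{k-1}}\le K^CR^{C/\log K}\prod_{i=1}^k\big(\mu_i^{c_i}\|f_i\|_{L^2}^2\big)^{\frac1{k-1}}.
\]
\end{prop}

\begin{proof}
At the cost of a factor $K^C$, we may assume that $R$ and the $1/\mu_i$ are nonnegative integer powers of $K$, and that $Q_0$ is parallel to the axes. From now on, implicit constants depend only on $n$.

Put $p=1/(k-1)$ and $\rho_i=|\calE_if_i|^2$. Then $\rho_i$ is the Fourier transform of a finite measure carried by $A_i-A_i$.

\emph{Averages.} Let $w_r(t)=\pi^{-1}r/(r^2+t^2)$, so that $w_r*w_s=w_{r+s}$. For a set $J$ of indices, let $T^J_r$ denote convolution with $w_r$ in each of the variables $x_l$, $l\in J$. We use three elementary facts.
\begin{enumerate}
\item[(i)] If $g\ge0$, then $T_r^Jg$ changes by at most a constant factor when $x_J$ moves by $O(r)$. Also $T^J_rT^J_sg\approx T^J_sg$ for $r\le s$.
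\item[(ii)] If $g\ge0$ is bounded and has spectrum in $\{|\zeta_l|\le2/r,\ l\in J\}$, then $g\les T_r^Jg$. Indeed, $g$ is reproduced by a Schwartz kernel at scale $r$ in those variables.
\item[(iii)] There is a function $\chi\approx w_1$ with spectrum in $[-1,1]$. One can convolve $w_1$ with a nonzero, nonnegative Schwartz function having spectrum in $[-1,1]$.
\end{enumerate}
Write $\rho_{i,r}=T_r^{\{1,\dots,d\}}\rho_i$. For $r=1,K,K^2,\dots,R$, let $\calC(r)$ be the partition of $Q_0$ into cubes $q$ of side $r$, with centers $c(q)$. Define
\[
a_i(r)=r^n\min(1,\mu_ir)^{-c_i},\qquad
M(r)=\sum_{q\in\calC(r)}\prod_{i=1}^k\big(a_i(r)\rho_{i,r}(c(q))\big)^p .
\]

\emph{The smallest scale.} By the third line of \eqref{chords} and (ii), $\rho_i\les T_1^J\rho_i$ with $J=\{i,k+1,\dots,d\}$. By (i), on a unit cube $q$ this majorant is comparable to a function of the variables $x_l$ with $l\le k$ and $l\ne i$. The Loomis--Whitney inequality in $\R^k$ gives
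\[
\int_q\prod_i\rho_i^p\les\prod_i\rho_{i,1}(c(q))^p .
\]
Summing over $q$, we obtain
\begin{equation}\label{bottom}
\int_{Q_0}\prod_i\rho_i^p\les M(1)\prod_i\mu_i^{c_ip}.
\end{equation}

\emph{The inductive step.} We claim that
\begin{equation}\label{step}
M(r)\les M(Kr),\qquad r<R .
\end{equation}
Let $J_i=\{i\}\cup I_i$ if $\mu_ir<1$, and $J_i=\{i\}$ otherwise. These sets are disjoint, and
\[
a_i(Kr)=K^{|J_i^c|}a_i(r).
\]
In the first case we also have $\mu_i\le1/(Kr)$. So in both cases \eqref{chords} shows that a vector $\zeta\in A_i-A_i$ with $|\zeta_l|\le1/r$ for all $l\notin J_i$ satisfies
\[
|\zeta_l|\le\frac2{Kr}\qquad\text{for all }l\in J_i .
\]

Convolve $\rho_i$ with $r^{-1}\chi(\cdot/r)$ in each variable outside $J_i$. The result is comparable to $T_r^{J_i^c}\rho_i$. By the last display, (ii) applies to it in the variables $J_i$ at scale $Kr$. Together with (i), this gives
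\[
\rho_{i,r}\les G_i:=T^{J_i}_{Kr}T_r^{J_i^c}\rho_i .
\]

Fix $Q\in\calC(Kr)$, and let $q\in\calC(r)$ lie in $Q$. By (i),
\[
\rho_{i,r}(c(q))\les g_i(q):=G_i\big(c(Q)_{J_i},\,c(q)_{J_i^c}\big).
\]
The right side depends only on $c(q)_{J_i^c}$. Its sum over the $K^{|J_i^c|}$ values of that point is
\[
\les K^{|J_i^c|}\,T_{Kr}^{J_i^c}G_i(c(Q))\les K^{|J_i^c|}\rho_{i,Kr}(c(Q)).
\]
Now \eqref{LWd} bounds the contribution of the cubes $q\subset Q$ to $M(r)$ by a constant times the contribution of $Q$ to $M(Kr)$. This proves \eqref{step}.

\emph{The largest scale.} Let $J=\{i\}$ if $\mu_iR\ge1$, and $J=\{i\}\cup I_i$ otherwise. Then
\[
\rho_{i,R}\les R^{-|J^c|}\sup_{x_J}\int\rho_i\,dx_{J^c}.
\]
In the first case the integral is $\approx\|f_i\|_{L^2}^2$, by Plancherel's theorem. In the second case, \eqref{chords} shows that two points of $A_i$ with the same $\xi_{J^c}$ differ by at most $2\mu_i$ in each coordinate. Plancherel's theorem in $\xi_{J^c}$ and the Cauchy--Schwarz inequality in $\xi_{I_i}$ then bound the integral by a constant times $\mu_i^{c_i}\|f_i\|_{L^2}^2$. In both cases $a_i(R)\rho_{i,R}\les\|f_i\|_{L^2}^2$, and so
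\[
M(R)\les\prod_i\|f_i\|_{L^2}^{2p}.
\]
Combining this with \eqref{bottom} and $\log R/\log K$ applications of \eqref{step} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CONE}]
Choose $K$ large in terms of $\epsilon$ and $n$, and then $t$ small in terms of $K,\nu,n$ and $\omega$. If $\mu_i>t$ for some $i$, we replace $S_i'$ by $S_i$ and $c_i$ by $0$; this costs only a constant. Split each $f_i$ into $O(t^{-d})$ pieces, each supported in a ball $B(\zeta_i,3t)$ with $\zeta_i\in S_i'$. It suffices to treat one piece of each $f_i$.

Let $v_i=N_i(\zeta_i)$ for $i\le k$. Complete $v_i$ to an orthonormal basis of the normal space of $S_i'$ at $\zeta_i$, by vectors $v_l$ with $l\in I_i$. Finally, add an orthonormal basis of the orthogonal complement of all these vectors. By (c), the resulting basis $v_1,\dots,v_d$ has determinant at least $\nu$ in absolute value. We use the coordinates $\xi_l=v_l\cdot\zeta$ for frequencies and $x=\sum x_lv_l$ for points.

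By (a), (b) and the choice of $t$, a difference $\zeta$ of two points of the $i$-th piece satisfies, in these coordinates,
\[
|\zeta|_\infty\le1,\qquad|\zeta_i|\le\kappa_iK^{-1}|\zeta|_\infty,\qquad|\zeta_l|\le K^{-1}|\zeta|_\infty+4\mu_i\quad(l\in I_i).
\]
The last bound is obtained by comparing each of the two points with a nearby point of $S_i'$. The piece is a Lipschitz graph, so $d\sigma\approx d\xi'$ on it. Since $N_i(\zeta_i^0)=v_i+O(\kappa_i)$, the set $RP$ lies in the box where $|x_l|\les R/\kappa_l$ for $l\le k$ and $|x_l|\les R$ for $l>k$.

Now replace $(x_l,\xi_l)$ by $(\kappa_lx_l,\xi_l/\kappa_l)$ for each $l\le k$. This can only increase $|\zeta|_\infty$. So the new frequency sets satisfy \eqref{chords}, with $4\mu_i$ in place of $\mu_i$, and the box becomes a cube of side $O(R)$. The integral $\int\prod_i|\calE_if_i|^{2/(k-1)}$ is multiplied by $\prod_l\kappa_l$. By Plancherel's theorem, $\|f_i\|_{L^2}^2$ is multiplied by $\prod_{l\ne i}\kappa_l$. These factors cancel in Proposition \ref{IND}, which therefore gives the theorem.
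\end{proof}

\section{The periodization argument for Theorem \ref{DICH}}

Let $L_n$ be the supremum of the $L\in[0,1)$ for which $\mathbf P(L)$ holds. Lemma \ref{EX} gives $L_n\le\frac12$, and Proposition \ref{AMP} gives assertion (2).

To prove (1), let $L<L_n$, and choose an integer $B$ such that $\mathbf P(L+1/B)$ holds. Consider an $L$-system and continuous, compactly supported $f_i$. For large integers $M$ define
\[
u_i(x)=\sum_{m\in\Z^n}f_i(Bm/M)\exp\Big(iBm\cdot x'+i\lfloor M\varphi_i(Bm/M)\rfloor x_i\Big).
\]
Rounding changes a difference of heights by at most $1$, while distinct points $Bm$ are at distance at least $B$. Hence the spectrum of $u_i$ is $(L+1/B,i)$-flat. As $M\to\infty$, convergence of Riemann sums gives
\[
(B/M)^nu_i(x/M)\to\calE_if_i(x),\qquad(B/M)^n\|u_i\|_{L^2(\T^d)}^2\to\|f_i\|_{L^2}^2 .
\]
By \eqref{PER},
\[
\int_{[-\pi M,\pi M]^d}\prod_i\big|(B/M)^nu_i(x/M)\big|^{2/n}\,dx\le(2\pi B)^d\prod_i\big((B/M)^n\|u_i\|_{L^2(\T^d)}^2\big)^{1/n}.
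\]
Fatou's lemma gives \eqref{MRE} for these $f_i$, and the general case follows by approximation.

It remains to prove (3). Suppose $L_n>0$. The decomposition in the proof of Theorem \ref{CONE}, with $k=d$, $c_i=0$ and $\kappa_i=1$, reduces compact transversal $C^1$ hypersurfaces to finitely many $K^{-1}$-systems, after linear changes of variables. Taking $K^{-1}<L_n$, we conclude by (1).

Suppose instead that $L_n=0$. For each integer $s\ge2$, Proposition \ref{AMP} and the mollification in Section \ref{SNU} produce an $s^{-1}$-system, with $\varphi_i^{(s)}\in C_c^\infty(\R^n)$, whose best constant in \eqref{MRE} is at least $s$. That constant is invariant under translations and dilations of the frequency space. We may therefore assume that, for different $s$, the functions $\varphi_i^{(s)}$ and the data witnessing this bound are supported in disjoint balls inside the unit ball. Since $\|\nabla\varphi_i^{(s)}\|_{L^\infty}\le1/s$, the series $\sum_s\varphi_i^{(s)}$ converges in $C^1$. Its sums form a $\frac12$-system, which is transversal, and \eqref{MRE} fails for it. \qed

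\end{document}
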